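\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\T{\mathbb S^1}
\def\homeo{\mathrm{Homeo}}
\def\psl{\mathrm{PSL}}
\def\conf{\mathrm{Conf}}
\def\alt{\mathrm{alt}}
\def\cP{\mathcal P}
\def\eps{\varepsilon}

\title{Discontinuous actions on the circle with at most $N$ fixed points}
\author{Claude}
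\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group of circle homeomorphisms has at most $N$ fixed points if each of its non-trivial elements does. Bonatti, Carnevale and Triestino classified the non-elementary groups of this kind which are not discrete. We prove a structure theorem which covers the discrete ones as well, for every $N$: the group acts properly discontinuously on $(20N+1)$-tuples of distinct points, unless it induces a non-discrete family of M\"obius maps along an interval or a Cantor set. We then show that the first case is abundant. The commutator subgroup of every non-elementary hyperbolic right-angled Coxeter group acts minimally on the circle, properly discontinuously on $M$-tuples for some $M$, and hence with boundedly many fixed points. This gives such actions for a closed hyperbolic $4$-manifold group, and for hyperbolic groups of arbitrarily large dimension.
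\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$ be an integer. A group of homeomorphisms is said to have \emph{at most $N$ fixed points} if the identity is its only element fixing more than $N$ points. Bonatti, Carnevale and Triestino \cite{BCT} asked for a description of these groups. We consider their question on the circle.

\begin{question}\label{q}
Which groups act on $\T$ with at most $N$ fixed points, and what do these actions look like?
\end{question}

On the line, the classical theorems of H\"older and Solodov were extended to $N=2$ by Carnevale \cite{Car25} and to all $N$ by Akhmedov \cite{Akh}: between global fixed points, the action is semi-conjugate to an affine one. On the circle, the first examples are the $k$-fold covers $\psl^{(k)}(2,\RR)$ of the M\"obius group, which have at most $2k$ fixed points. Call a subgroup of $\homeo_+(\T)$ \emph{elementary} if it preserves a probability measure. Call it \emph{locally discrete} if no sequence of non-trivial elements converges uniformly to the identity on an open interval meeting its minimal set.

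\begin{theorem}[{\cite[Theorem C]{BCT}}]\label{t.bct}
A non-elementary subgroup of $\homeo_+(\T)$ with at most $N$ fixed points is either locally discrete, or conjugate to a dense subgroup of some $\psl^{(k)}(2,\RR)$.
\end{theorem}

This leaves the discrete groups. Kova\v{c}evi\'c \cite{Kov} showed that they need not come from $\psl(2,\RR)$, even for $N=2$. Her construction was developed by Carnevale \cite{Car26}, and it led to a conjecture of Bonatti on the case $N=2$ (see Kim and Triestino \cite{KT}). For larger $N$ there are examples of another nature, such as the fundamental group of a pseudo-Anosov mapping torus acting on the circle at infinity of the fiber. We know of no earlier structure theorem for the discrete case and general $N$.

Let $\conf_M$ be the space of $M$-tuples of distinct points of $\T$. By the convergence group theorem \cite{Tuk,Gab,CJ}, the groups acting properly discontinuously on $\conf_3$ are the conjugates of Fuchsian groups; see Monclair \cite{Mon} for a version adapted to $\psl^{(k)}(2,\RR)$. A group acting properly discontinuously on $\conf_M$ has at most $M-1$ fixed points, since a non-trivial element with a fixed point has infinite order. Our first result is a converse. The only obstruction is a local form of the one in Theorem \ref{t.bct}.

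\begin{definition}
A \emph{chart} is a continuous, non-decreasing, proper surjection $\pi:I\to J$ from an open interval of $\T$ to an open interval of $\RR\subset\RR\mathrm P^1$. An element $g$ \emph{induces} a homeomorphism $\bar g:L\to L'$ between open subintervals of $J$ if $\pi g=\bar g\pi$ on $\pi^{-1}(L)$. The chart is \emph{M\"obius} for a group $G$ if every homeomorphism induced by an element of $G$ is the restriction of an element of $\psl(2,\RR)$. It is \emph{non-discrete} if, on some interval $L$, a sequence of non-trivial induced maps converges uniformly to the identity.
\end{definition}

\begin{theoremA}\label{tA}
Let $G\le\homeo_+(\T)$ have at most $N$ fixed points. Then exactly one of the following holds:
\begin{enumerate}
\item $G$ acts properly discontinuously on $\conf_{20N+1}$;
\item $G$ has a non-discrete M\"obius chart.
\end{enumerate}
More precisely, every sequence of distinct elements of $G$ has a subsequence $(g_n)$ of one of two kinds. Either $g_n$ converges to a locally constant map, locally uniformly outside a set of at most $10N$ points. Or the elements $g_n^{-1}g_m$, for $n\ne m$, induce on a fixed interval of a M\"obius chart non-trivial maps which tend to the identity as $n,m\to\infty$.
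\end{theoremA}

Thus, in the absence of non-discrete M\"obius charts, having boundedly many fixed points is \emph{equivalent} to acting properly discontinuously on some $\conf_M$.

\begin{remark}
The constant $20$ is not optimized, but lattices in $\psl^{(k)}(2,\RR)$ show that the length of the tuples must grow linearly with $N$. The second alternative is local, and $\pi$ cannot be required to be injective, even for minimal actions: the constructions of \cite{Kov,Car26} may start by blowing up a non-discrete subgroup of $\psl(2,\RR)$.
\end{remark}

For minimal actions we also get a global dichotomy, which extends the classical fact that discrete M\"obius groups are discontinuous.

\begin{theoremA}\label{tB}
Let $G\le\homeo_+(\T)$ act minimally with at most $N$ fixed points. Then either $G$ is conjugate to a non-discrete subgroup of some $\psl^{(k)}(2,\RR)$, or it acts freely and properly discontinuously on a dense open invariant subset of $\conf_{20N+1}$.
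\end{theoremA}

We turn to the first half of Question \ref{q}. One might expect discrete groups with boundedly many fixed points to be tied to surfaces and $3$-manifolds. They are not.

\begin{theoremA}\label{tC}
Let $W$ be a right-angled Coxeter group which is word-hyperbolic and not virtually cyclic. Then its finite-index subgroup $[W,W]$ has a faithful minimal action on $\T$ which is properly discontinuous on $\conf_M$ for some $M$. In particular, this action has at most $M-1$ fixed points.
\end{theoremA}

\begin{corA}\label{cD}
The fundamental group of some closed hyperbolic $4$-manifold, and torsion-free hyperbolic groups of arbitrarily large cohomological dimension, act on $\T$ as in Theorem \ref{tC}. On the other hand, a torsion-free hyperbolic subgroup of $\homeo_+(\T)$ with at most $N$ fixed points and no non-discrete M\"obius chart has cohomological dimension at most $20N$.
\end{corA}

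After the preliminaries of Section \ref{s.prelim}, we study in Section \ref{s.limits} the pointwise limits of sequences in $G$. The main point is that a non-trivial element moves all but $5N$ of the intervals of constancy of such a limit off themselves (Lemma \ref{l.plateaus}). This gives Theorem \ref{tB}. In Section \ref{s.charts} we turn a limit with too many steps into a M\"obius chart, which proves Theorem \ref{tA}. The method of counting crossings with elements close to the identity comes from \cite{BCT}, and that of measuring intervals by the orbits of such elements goes back to H\"older. Section \ref{s.coxeter} is independent of Sections \ref{s.prelim}--\ref{s.charts}, except for the bound in Corollary \ref{cD}. There we construct a circular order on $W$, one generator at a time, and prove Theorem \ref{tC}.

\section{Preliminaries}\label{s.prelim}

Until the end of Section \ref{s.charts}, $G\le\homeo_+(\T)$ has at most $N$ fixed points. We write $\T=\RR/\ZZ$ and let $\widetilde G$ be the group of all lifts to $\RR$ of elements of $G$. Points and intervals in $\ZZ$-invariant families are always counted modulo $\ZZ$.

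Let $E$ be the closure of $\widetilde G$ among maps $\RR\to\RR$, for pointwise convergence. Its elements are non-decreasing and commute with $x\mapsto x+1$. A sequence in $E$ which is bounded at one point has a convergent subsequence, by Helly's theorem, and has a limit in $E$ along any ultrafilter. As usual for enveloping semigroups, $E$ is closed under composition. Indeed, for $\psi\in E$ we have $\widetilde G\psi\subset E$ because elements of $\widetilde G$ are continuous, and then $E\psi\subset E$ by taking limits.

Two maps $\alpha,\beta$ \emph{cross} in an interval if $\alpha-\beta$ takes both positive and negative values on it. A function \emph{alternates} at $x_1<\dots<x_p$ if its values at these points are alternately positive and negative.

\begin{lemma}\label{l.cross}
Two elements $\alpha,\beta\in E$ cross in at most $N$ open intervals with pairwise disjoint projections to $\T$. Moreover, $\alpha-\beta$ does not alternate at $N+2$ points of an interval of length less than $1$.
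\end{lemma}

\begin{proof}
Only finitely many strict inequalities are involved, so we may assume that $\alpha,\beta\in\widetilde G$. If either statement fails, then $\beta^{-1}\alpha$ projects to a non-trivial element of $G$ with $N+1$ fixed points.
\end{proof}

\section{Limits of sequences}\label{s.limits}

Let $\varphi\in E$ be the limit of a sequence $(g_n)$ in $\widetilde G$. Denote by $R(\varphi)$ the closed set of points near which $\varphi$ is not constant. It is non-empty and $\ZZ$-invariant. We call the components of its complement the \emph{plateaus} of $\varphi$. If $x<y$, then
\begin{equation}\label{e.R}
(x,y)\cap R(\varphi)\ne\varnothing\ \Longrightarrow\ \varphi(x)<\varphi(y)\ \Longrightarrow\ g_n^{-1}g_m(x)<y\text{ and }g_n^{-1}g_m(y)>x
\end{equation}
for all large $n,m$.

\subsection{Displacing plateaus}

\begin{lemma}\label{l.plateaus}
For every non-trivial $v\in G$, at most $5N$ plateaus $U$ of $\varphi$ satisfy $v(U)\cap U\neq\varnothing$ in $\T$.
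\end{lemma}

\begin{proof}
After extraction, $g_n^{-1}\varphi$ converges to some $\chi\in E$. If $x<r<y$ with $r\in R(\varphi)$, then $\varphi(x)<\varphi(y)$, so $g_n^{-1}\varphi(x)<y$ and $g_n^{-1}\varphi(y)>x$ for large $n$. Letting $y$ or $x$ tend to $r$, we get
\begin{equation}\label{e.chi}
\chi\le r\text{ on }(-\infty,r),\qquad \chi\ge r\text{ on }(r,+\infty)\qquad\text{for every }r\in R(\varphi).
\end{equation}
Hence $\chi$ is constant on each plateau $U$, with a value $t_U\in\overline U$. If $t_U\in U$, then $\chi$ crosses the identity in $U$, so this happens for at most $N$ plateaus. At most $2N$ plateaus have a fixed point of $v$ in their closure.

Let $U=(a,b)$ be any other plateau which meets its image, and lift $v$ so that $v(U)\cap U\ne\varnothing$ in $\RR$. The map $\chi'=v\chi v^{-1}\in E$ does not depend on the lift, and satisfies \eqref{e.chi} for $r\in v(R(\varphi))$. We claim that $\chi$ and $\chi'$ cross in $U$ or in $v(U)$. By symmetry we may assume that $a<v(a)<b<v(b)$. On $(v(a),b)$ we have $\chi=t_U<v(t_U)=\chi'$.
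\begin{itemize}
\item If $t_U=b$, then on $(a,v(a))$ we have $\chi'\le v(a)<b=\chi$, so the maps cross in $U$.
\item If $t_U=a$, then on $(b,v(b))$ we have $\chi\ge b>v(a)=\chi'$, so the maps cross in $v(U)$.
\end{itemize}
By Lemma \ref{l.cross}, $\chi$ and $\chi'$ cross in at most $N$ intervals $U$ and at most $N$ intervals $v(U)$. The total is at most $N+2N+2N$.
\end{proof}

\begin{lemma}\label{l.isolated}
If the $g_n$ project to distinct elements of $G$, then $R(\varphi)$ has at most $10N$ isolated points.
\end{lemma}

\begin{proof}
Take finitely many isolated points $b_1,\dots,b_p$. Let $U_i^-,U_i^+$ be the plateaus adjacent to $b_i$. Choose $y_i$ strictly between the values of $\varphi$ on them, and different from every $g_n(b_i)$. For large $n$, the point $y_i$ lies in $g_n(U_i^-)$ or in $g_n(U_i^+)$. There are $n\neq m$ for which the same option holds for every $i$. Each $b_i$ is then an endpoint of a plateau which meets its image under $g_n^{-1}g_m$, so $p\le10N$ by Lemma \ref{l.plateaus}.
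\end{proof}

\begin{lemma}\label{l.tuples}
Let $(g_n)$ be a sequence in $G$, and suppose that $x^n\to x$ and $g_n(x^n)\to y$ in $\conf_M$. If lifts of the $g_n$ converge to $\varphi$, then $R(\varphi)$ meets each of the $M$ closed arcs into which $x$ divides $\T$.
\end{lemma}

\begin{proof}
Let $x_i<x_{i+1}$ be lifts of consecutive points of $x$. Along a subsequence, the images of the corresponding points of $x^n$ converge to real numbers $y_i<y_{i+1}$. For every $\eps>0$ we get $\varphi(x_i-\eps)\le y_i<y_{i+1}\le\varphi(x_{i+1}+\eps)$. So $[x_i,x_{i+1}]$ is not contained in a plateau.
\end{proof}

\subsection{The domain of discontinuity}

\begin{proof}[Proof of Theorem \ref{tB}]
A minimal elementary group is conjugate to a dense group of rotations. By Theorem \ref{t.bct}, we may therefore assume that $G$ is locally discrete. Set $M=20N+1$, and call an open set of $\conf_M$ \emph{wandering} if it is disjoint from its image under each non-trivial element of $G$.

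We show that every non-empty open set $O\subset\conf_M$ contains a non-empty wandering one. Take $x\in O$. If $x$ has no wandering neighborhood, there are non-trivial $g_n\in G$ and $x^n\to x$ with $g_n(x^n)\to x$. No element occurs infinitely often, as it would fix $M$ points. So we may assume that the $g_n$ are distinct and that their lifts converge to some $\varphi$.

If $R(\varphi)$ contained an interval, then by \eqref{e.R} the elements $g_n^{-1}g_{n+1}$ would converge uniformly to the identity on a smaller interval. Hence $R(\varphi)$ is nowhere dense. Take $x'\in O$ close to $x$ with all its coordinates in plateaus. By Lemma \ref{l.tuples}, a plateau contains at most three of them, so more than $5N$ plateaus are involved. By Lemma \ref{l.plateaus}, the product of the plateaus containing the coordinates of $x'$ is a wandering neighborhood of $x'$.

Finally, take a maximal family of wandering open sets with pairwise disjoint orbits. The union of these orbits is open and dense, and $G$ acts on it freely and properly discontinuously.
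\end{proof}

\section{M\"obius charts}\label{s.charts}

Throughout this section, $(g_n)$ is a sequence of lifts of distinct elements of $G$ converging to $\varphi$, and $R(\varphi)$ has more than $10N$ points. We write $w_{n,m}=g_n^{-1}g_m$.

\subsection{Construction of the chart}

By Lemma \ref{l.isolated}, removing the isolated points of $R(\varphi)$ leaves a non-empty perfect set $P$. Let $\pi:\RR\to\RR$ be the distribution function of an atomless probability measure on $\T$ with support $P/\ZZ$. Thus $\pi$ is continuous and commutes with $x\mapsto x+1$, and for $x<y$ we have $\pi(x)<\pi(y)$ if and only if $(x,y)$ meets $P$. By \eqref{e.R}, $\pi w_{n,m}$ converges pointwise to $\pi$. As these maps are monotone and $\pi$ is continuous,
\begin{equation}\label{e.null}
\pi w_{n,m}\to\pi\quad\text{uniformly as }n,m\to\infty.
\end{equation}

\begin{lemma}\label{l.chart}
After extraction, there is an open interval $J$ of length less than $1$ with the following property. For all $n\ne m$ we have $\pi w_{n,m}=\bar w_{n,m}\pi$ over a fixed neighborhood of $\overline J$, where $\bar w_{n,m}$ is continuous, strictly increasing and without fixed points.
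\end{lemma}

\begin{proof}
Fix $w=w_{n,m}$ with $n\ne m$. Call a plateau $U$ of $\varphi$ \emph{bad} for $w$ if $\pi$ is not constant on $w(U)$. In that case, \eqref{e.null} shows that $w(U)$ meets its image under $w_{k,k+1}$ for all large $k$. The intervals $w(U)$ are the plateaus of $\varphi w^{-1}=\lim_k g_kw^{-1}$. By Lemma \ref{l.plateaus}, at most $5N$ plateaus are bad for $w$.

Let $\Sigma_{n,m}\subset\RR/\ZZ$ be the image under $\pi$ of the fixed points of $w$ and of the plateaus which are bad for $w$ or for $w^{-1}$. It has at most $11N$ points, so it misses one of any $11N+1$ disjoint closed arcs. By Ramsey's theorem, after extraction all the sets $\Sigma_{n,m}$ miss the same arc, which we lift to an interval $J'$.

The interior of a fiber of $\pi$ consists of plateaus and finitely many points. So each $w_{n,m}^{\pm1}$ maps every fiber over $J'$ into a fiber. Take $J$ with closure in the interior of $J'$, and discard finitely many terms. By \eqref{e.null}, both $w_{n,m}$ and its inverse then descend to continuous maps near $\overline J$, and these are inverse to each other. A fixed point of $\bar w_{n,m}$ would give a compact fiber mapped into itself, hence a fixed point of $w_{n,m}$ over $J'$.
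\end{proof}

We regard $\pi:\pi^{-1}(J)\to J$ as a chart. In the rest of the section we shrink $J$ and change its coordinate several times.

\subsection{Finding a flow}

Let $u_n$ be whichever of $w_{n,n+1}^{\pm1}$ satisfies $\bar u_n(s)>s$ on $J$. Let $\nu_n$ be the counting measure on the $\bar u_n$-orbit of the left endpoint of $J$. For $s<t$ in $J$, the number of steps that $\bar u_n$ needs to carry $s$ beyond $t$ is $\nu_n[s,t]$ or $\nu_n[s,t]+1$. The same holds for $\bar u_n^{-1}$ carrying $t$ beyond $s$. In particular $\nu_n[s,t]\to\infty$.

Fix a non-principal ultrafilter $\omega$. A \emph{scale} is a sequence of integers $k_n\to\infty$. It defines a finitely additive function on subintervals of $J$,
\[
\mu(A)=\lim_\omega\frac{\nu_n(A)}{k_n}\in[0,\infty],
\]
which vanishes on points. From now on, intervals are non-degenerate.

\begin{lemma}\label{l.level}
For every scale, every $m$ and every $c>0$, the function $s\mapsto\mu[s,\bar u_m(s)]-c$ does not alternate at $N+2$ points.
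\end{lemma}

\begin{proof}
Let $x\in\pi^{-1}(s)$. If $\mu[s,\bar u_m(s)]<c$, then $u_n^{\lfloor ck_n\rfloor}(x)>u_m(x)$ for $\omega$-almost all $n$. If $\mu[s,\bar u_m(s)]>c$, the opposite inequality holds. Apply Lemma \ref{l.cross}.
\end{proof}

The next lemma rules out that the speed of $\bar u_n$ is of a different order of magnitude at every place. The argument is a non-linear form of the sharpness of Descartes' rule of signs.

\begin{lemma}\label{l.regular}
There are a scale and an open interval $L\subset J$ such that $0<\mu(A)<\infty$ for every compact interval $A\subset L$.
\end{lemma}

\begin{proof}
Assume the contrary.

\begin{claim*}
Every open interval $L\subset J$ contains a compact interval $A$ and an open interval $L'$, disjoint from $A$, such that $\lim_\omega\nu_n(A')/\nu_n(A)=\infty$ for every interval $A'\subset L'$.
\end{claim*}

\begin{proof}[Proof of claim]
Take $N+2$ disjoint compact intervals $B_i\subset L$. Let $A$ be one of them with the least $\nu_n$-mass for $\omega$-almost all $n$, and use the scale $k_n=\nu_n(A)$. Then $\mu(B_i)\ge1$ for all $i$.

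Suppose that each space between consecutive $B_i$ contains an interval of mass $0$. For large $m$, each of these contains an interval $[s,\bar u_m(s)]$. Each $B_i$ is covered by finitely many intervals $[s,\bar u_m(s)]$ with $s\in B_i$, and one of them has positive mass. For small $c$, this contradicts Lemma \ref{l.level}.

So in one of these spaces $L'$ every interval has positive mass. By our assumption, every interval in $L'$ then has infinite mass.
\end{proof}

Set $L_{-1}=J$. For $j=0,\dots,N+1$, apply the claim to $L_{j-1}$ to get $A_j,L_j\subset L_{j-1}$. The intervals $A_j$ are disjoint. Choose $s_j$ in the interior of $A_j$ and $x_j\in\pi^{-1}(s_j)$. Choose signs $\eps_j=\pm1$ which alternate when the $s_j$ are listed from left to right. We construct $\Theta_j\in E$ such that
\begin{equation}\label{e.theta}
\eps_i\bigl(\pi\Theta_j(x_i)-s_i\bigr)>0\ \text{ for }0\le i\le j,\qquad\text{and}\qquad\pi\Theta_j=\pi\ \text{ on }\pi^{-1}(L_j).
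\end{equation}
For $j=N+1$ this contradicts Lemma \ref{l.cross}, applied to $\Theta_{N+1}$ and the identity.

Start with $\Theta_{-1}=\mathrm{id}$. Given $\Theta_{j-1}$, put
\[
V_n=u_n^{\eps_j}\Theta_{j-1}\in E,\qquad k_n=\nu_n(A_j)+1,\qquad\Theta_j=\lim_\omega V_n^{k_n}.
\]
On $\pi^{-1}(L_{j-1})$ we have $\pi V_n=\bar u_n^{\eps_j}\pi$. Crossing any subinterval of $L_j$ takes many more than $k_n$ steps, so $\pi V_n^{k_n}\to\pi$ on $\pi^{-1}(L_j)$ along $\omega$. In particular $\Theta_j$ is finite, and the second condition in \eqref{e.theta} holds.

Since $V_n$ is non-decreasing, each of its forward orbits is monotone. The orbit of $x_j$ leaves $\pi^{-1}(A_j)$ in the direction $\eps_j$ within $k_n$ steps, which gives the first condition for $i=j$. For $i<j$, we have $\pi V_n(x_i)\to\pi\Theta_{j-1}(x_i)$ by \eqref{e.null}, and further iterates can only move in the direction $\eps_i$. This gives the first condition for $i<j$.
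\end{proof}

Let $\cP$ be the set of homeomorphisms between open subintervals of $J$ which, on each compact subinterval of their domain, are uniform limits of maps induced by elements of $G$. It is closed under restriction, composition, inversion and locally uniform limits. By Lemma \ref{l.cross},
\begin{equation}\label{e.P}
\text{the difference of two elements of $\cP$ does not alternate at $N+2$ points.}
\end{equation}

\begin{lemma}\label{l.flow}
After shrinking $J$ and changing its coordinate, $\cP$ contains every translation between subintervals of $J$.
\end{lemma}

\begin{proof}
Take the scale and the interval $L$ of Lemma \ref{l.regular}. There is a strictly increasing function $F:L\to\RR$ with $F(t)-F(s)=\mu[s,t]$ for $s<t$.

Suppose that $F$ has $N+1$ discontinuities, and let $c>0$ be smaller than the jumps. Choose points of continuity between them. For large $m$, the mass $\mu[s,\bar u_m(s)]$ is less than $c$ at these points, and greater than $c$ when $s$ is just to the left of one of the discontinuities. This contradicts Lemma \ref{l.level}.

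So $F$ is a homeomorphism onto its image on some open subinterval. We take this subinterval as the new $J$, and $F$ as the coordinate. For $\tau>0$, the definition of $\mu$ gives $\lim_\omega\bar u_n^{\lfloor\tau k_n\rfloor}(s)=s+\tau$ whenever $s,s+\tau\in J$. The convergence is locally uniform, by monotonicity.
\end{proof}

\subsection{From translations to M\"obius maps}

We write $T_a$ for the translation by $a$.

\begin{lemma}\label{l.smooth}
Every $f\in\cP$ is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
We first show that $f$ is locally Lipschitz outside a finite set. Otherwise, take $N+2$ points near which $f$ is not Lipschitz. Between them choose points $q_i$ of differentiability, and take $c>\max f'(q_i)$. Near each of the former points there are $x<y$ with $f(y)-f(x)>c(y-x)$. Since
\[
\frac1a\int_x^y\bigl(f(s+a)-f(s)\bigr)\,ds\longrightarrow f(y)-f(x)\qquad\text{as }a\to0,
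\]
for every small $a>0$ there is $s\in[x,y]$ with $f(s+a)>f(s)+ca$. At the points $q_i$ the opposite inequality holds. So $fT_a$ and $T_{ca}f$ contradict \eqref{e.P}.

The same applies to $f^{-1}$. Hence $f$ and $f^{-1}$ are locally absolutely continuous. The function $X_f=1/f'$ is defined almost everywhere, and is locally essentially bounded outside a finite set.

Let $f_1,\dots,f_p\in\cP$ be defined on an interval $L$, and let $c_1,\dots,c_p\in\RR$. For small $t$, let $h_t\in\cP$ be the composition of the maps $f_i^{-1}T_{c_it}f_i$. At every point $s$ where all the $f_i$ have finite non-zero derivative,
\[
h_t(s)=s+t\sum_i c_iX_{f_i}(s)+o(t).
\]
By \eqref{e.P}, the function $\sum c_iX_{f_i}$ does not alternate at $N+2$ such points. But given $N+2$ linearly independent functions on a set, there are $N+2$ points at which their combinations take arbitrary values. Therefore the functions $X_f$, for $f\in\cP$ defined on $L$, span a space $\mathcal V(L)$ of dimension at most $N+1$, modulo null sets.

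Now fix $f$, and let $L$ be a relatively compact subinterval of its domain. For small $a$, the translate $X_f(\,\cdot+a)=X_{fT_a}$ belongs to $\mathcal V(L)$. If $X_f$ were essentially unbounded near a point of $L$, its translates would be unbounded near different points, and would span a space of infinite dimension. So $X_f$ is locally essentially bounded. Applying this to $f^{-1}$, we see that $1/X_f$ is too.

The mollifications of $X_f$ are averages of translates, so they belong to $\mathcal V(L)$, and they converge to $X_f$ in $L^1(L)$. The smooth elements of $\mathcal V(L)$ form a subspace of finite dimension, which is closed. Hence $X_f$ agrees almost everywhere with a smooth positive function. As $f$ is absolutely continuous, it is a smooth diffeomorphism.
\end{proof}

We use Lie's classification on the line (see \cite[Chapter 2]{Olv}): a finite-dimensional Lie algebra of analytic vector fields which contains a non-vanishing field is locally, in a suitable coordinate $s$, one of
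\begin{equation}\label{e.lie}
\langle\partial\rangle,\qquad\langle\partial,s\partial\rangle,\qquad\langle\partial,s\partial,s^2\partial\rangle,\qquad\text{where }\partial=d/ds.
\end{equation}

\begin{lemma}\label{l.mobius}
After shrinking $J$ and changing its coordinate again, every element of $\cP$ is a M\"obius map.
\end{lemma}

\begin{proof}
For an open interval $L\subset J$, let $\mathfrak g(L)$ be the set of smooth vector fields on $L$ whose flow belongs to $\cP$, for small times, on each relatively compact subinterval. The flows of a sum and of a bracket are limits of products of the given flows, so $\mathfrak g(L)$ is a Lie algebra. By \eqref{e.P}, none of its elements alternates at $N+2$ points, so its dimension is at most $N+1$.

This algebra contains $\partial$, hence is closed under differentiation. So its elements satisfy linear differential equations with constant coefficients, and they are analytic. In particular, restriction to a subinterval is injective. Replace $J$ by an interval on which the dimension is maximal, so that all restrictions are isomorphisms. Then shrink $J$ and change the coordinate so that $\mathfrak g(J)$ is one of the algebras \eqref{e.lie}.

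By Lemma \ref{l.smooth}, any $f:L\to L'$ in $\cP$ pulls $\mathfrak g(L')$ back to $\mathfrak g(L)$. In the first two cases it preserves the line $\langle\partial\rangle$, which is the whole algebra or its derived algebra. Then $f'$ is constant. In the third case $1/f'$, $f/f'$ and $f^2/f'$ are polynomials of degree at most $2$. So $f$ is a rational function and $f^2$ has degree at most $2$. Hence $f$ has degree $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
Given a sequence of distinct elements of $G$, extract a subsequence whose lifts converge to some $\varphi$. If $R(\varphi)$ has at most $10N$ points, the subsequence is of the first kind, since the convergence is locally uniform on plateaus. Otherwise Lemmas \ref{l.chart} and \ref{l.mobius}, together with \eqref{e.null}, give a further subsequence of the second kind. In that case $G$ has a non-discrete M\"obius chart.

Suppose that $G$ does not act properly discontinuously on $\conf_{20N+1}$. Then there is a sequence of distinct elements as in Lemma \ref{l.tuples}, with $M=20N+1$. A point belongs to at most two of the arcs in that lemma, so $R(\varphi)$ has more than $10N$ points, and (2) holds.

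Conversely, suppose that $G$ has a non-discrete chart. The corresponding sequence in $G$ takes infinitely many values. It converges to the identity at every point over $L$ whose fiber is a single point, and there are infinitely many such points. So $G$ does not act properly discontinuously on any $\conf_M$.
\end{proof}

\section{Actions of right-angled Coxeter groups}\label{s.coxeter}

We use the usual notation for arcs in a circularly ordered set. For subsets $U,V$, let $\alt(U,V)$ be the supremum of the integers $p$ for which there are distinct points $u_1,v_1,\dots,u_p,v_p$, in this cyclic order, with $u_i\in U$ and $v_i\in V$. Note that $\alt(U\cup U',V)\le\alt(U,V)+\alt(U',V)$.

A sequence of distinct points is \emph{monotone} if all its initial segments are in cyclic order, or all are in reverse cyclic order. In a countable set, if $\alt(U,V)=\infty$, then some monotone sequence lies alternately in $U$ and $V$. To see this, embed the set in $\T$ and find by bisection a point such that the alternation is infinite in all its left neighborhoods, or in all its right neighborhoods.

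\subsection{Shuffling two circular orders}

The following operation is related to the surgeries of \cite{Kov,Car26} and to the amalgamation of orders in \cite{BG,CG}. Here we need it along infinite subsets, with control on alternation.

Let $X=X^-\sqcup X^+$. Let $C^\pm\subset X^\pm$ be non-empty subsets, called the \emph{faces}, matched by a bijection $c^-\mapsto c^+$. A circular order on $X$ is \emph{shuffled} if:
\begin{itemize}
\item[(S1)] every arc $(x,y]$ with $x\in X^+$ and $y\in X^-$ meets $C^-$;
\item[(S2)] every arc $(c^-,c^+)$ is contained in $X^-\smallsetminus C^-$.
\end{itemize}

\begin{lemma}\label{l.shuffle}
Circular orders on $X^-$ and $X^+$ for which the matching is order-preserving have a unique common shuffled extension.
\end{lemma}

\begin{proof}
Fix a matched pair $c_0^\pm$, and cut $X^\pm$ into a linear order starting at $c_0^\pm$. Define the \emph{place} of $x\in X^\pm$ as the set of matched pairs with $c^\pm\le x$. Places are totally ordered by inclusion. Order $X$ first by place, then by putting $X^-$ before $X^+$, and then by the given orders. The associated circular order satisfies (S1) and (S2).

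Conversely, cut any shuffled extension at $c_0^-$. By (S2), a point $x\in X^+$ satisfies $c^-<x$ if and only if $c^+\le x$. So the place is a non-decreasing function on $X$. By (S1), among points with the same place those of $X^-$ come first.
\end{proof}

\begin{lemma}\label{l.adj}
In a shuffled order, let $X'$ be one of the two sides, $D$ its face, and $X''$ the other side.
\begin{enumerate}
\item If $a,b\in X'$ and $(a,b)$ meets $X''$, then $(a,b]$ meets $D$.
\item If $B\subset X'\smallsetminus D$, then $\alt(B,X'')\le\max\{1,\alt(B,D)\}$.
\item If $B\subset X'\smallsetminus D$ and $\alt(B,D)<\infty$, then each $z\in X''$ is joined to a point of $D$ by an arc which avoids $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in(a,b)\cap X''$. If $X'=X^-$, apply (S1) to $(z,b]$. If $X'=X^+$, then $(a,z]$ contains some $c^-$ by (S1), and $c^+\in(a,b]$ by (S2). This proves (1), and (2) follows.

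If (3) fails, then $z$ lies in an arc $(a,b)$ with endpoints in $B$. By (1), this arc contains some $d\in D$. Between $d$ and $z$ there is a point of $B$, which can replace one of the endpoints. Repeating this, we get $\alt(B,D)=\infty$.
\end{proof}

\subsection{Tame orders}

Let $W$ be as in Theorem \ref{tC}, with standard generators $s_1,\dots,s_r$ and the word metric. Let $\overline W=W\cup\partial W$ be its Gromov compactification. We refer to \cite{Dav} for standard facts on Coxeter groups. Let $\theta:W\to(\ZZ/2)^r$ be the abelianization, and set
\[
W_k=\langle s_1,\dots,s_k\rangle,\qquad\Gamma_k=W_k\cap\ker\theta.
\]
The subgroups $W_k$ are convex in $W$, and $\Gamma=\Gamma_r=[W,W]$ is torsion-free.

\begin{definition}
A circular order on a subset of $W$ is \emph{tame} if every monotone sequence converges in $\overline W$.
\end{definition}

This is an order-theoretic form of the existence of a Cannon--Thurston map \cite{CT}. In a tame order, two subsets with disjoint closures in $\overline W$ have finite alternation.

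\begin{proposition}\label{p.tame}
For every $k$, the set $W_k$ has a tame circular order which is invariant under left multiplication by $\Gamma_k$.
\end{proposition}

\begin{proof}
The case $k=0$ is trivial. Assume the result for $k-1$ and write $s=s_k$. Let $\Lambda$ be the subgroup generated by those $s_i$, with $i<k$, which commute with $s$. Then
\[
W_k=W_{k-1}*_\Lambda(\Lambda\times\langle s\rangle).
\]
Call the cosets $gW_{k-1}\subset W_k$ \emph{pieces}, and the cosets $g\Lambda$ \emph{faces}. The pieces are the vertices of a tree $\mathcal T$. Each edge is a pair of faces $g\Lambda$, $gs\Lambda$ lying in adjacent pieces, matched by right multiplication by $s$.

A piece is \emph{even} or \emph{odd} according to the $k$-th coordinate of $\theta$ on it, and adjacent pieces have opposite parities. For an edge $e$, let $C_e^-$ be its face in the even piece and $C_e^+$ its face in the odd piece. The edge divides $W_k$ into two convex half-spaces $X_e^\pm\supset C_e^\pm$. A point lies \emph{beyond} a face if it belongs to the half-space of the corresponding edge which does not contain that face.

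Each piece can be written as $gW_{k-1}$, where the first $k-1$ coordinates of $\theta(g)$ vanish. Such a $g$ is unique up to right multiplication by $\Gamma_{k-1}$. So left multiplication by $g$ gives the piece a well-defined tame circular order, and $\Gamma_k$ preserves this family of orders. For $a\in W_{k-1}$, the piece adjacent along $ga\Lambda$ is $g'W_{k-1}$ with $g'=gasa^{-1}$. The first $k-1$ coordinates of $\theta(g')$ vanish, and $(gal)s=g'al$ for $l\in\Lambda$. Hence all the matchings are order-preserving.

\begin{claim}\label{c.faces}
Two distinct faces of a piece have finite alternation.
\end{claim}

\begin{proof}[Proof of claim]
The reflection $\rho=gsg^{-1}$ moves each point of $g\Lambda$ a distance $1$, so it fixes all the limit points of this face in $\partial W$. Let $\rho'$ be the reflection associated with another face of the same piece. Then $\rho$ and $\rho'$ invert distinct edges of $\mathcal T$, so $\rho\rho'$ has infinite order. As $W$ is hyperbolic, $\rho\rho'$ has exactly two fixed points in $\partial W$, and $\rho$ exchanges them. Therefore $\rho$ and $\rho'$ have no common fixed point in $\partial W$, and the two faces have disjoint closures.
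\end{proof}

\begin{claim}\label{c.exist}
There is a unique circular order on $W_k$ which extends the orders of the pieces and is shuffled along every edge.
\end{claim}

\begin{proof}[Proof of claim]
It suffices to prove this for the union of the pieces of a finite subtree, which we do by adding one leaf at a time. Conditions (S1) and (S2) pass to subtrees, so uniqueness follows from Lemma \ref{l.shuffle}. For existence, let the new piece be attached to the old set along the old face $D$, and extend the order by Lemma \ref{l.shuffle}. We must check that the result is still shuffled along each old edge $e$.

Let $C$ be the face of $e$ on the same side as $D$, and $C'$ the other one. If $D$ lies in the piece of $C$, then $\alt(C,D)<\infty$ by Claim \ref{c.faces}. Otherwise $D$ lies beyond another face of that piece, and the same holds by Claim \ref{c.faces} and Lemma \ref{l.adj}(2). Applying Lemma \ref{l.adj}(2) to $e$ in the old set, we also get $\alt(D,C')<\infty$.

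All the new points are on the same side of $e$ as $D$. Let $z$ be a new point, and $y$ an old point on the opposite side of $e$. By Lemma \ref{l.adj}(3), applied to the new edge, $z$ is joined to some $d\in D$ by an arc avoiding $C\cup C'\cup\{y\}$. So (S1) for the points $z,y$ follows from (S1) for the old points $d,y$. Likewise, if $z\in(c^-,c^+)$ for a matched pair of $e$, then $d\in(c^-,c^+)$. This forces $d\in X_e^-$, so $z\in X_e^-\smallsetminus C_e^-$, and (S2) holds.
\end{proof}

By uniqueness, this order is $\Gamma_k$-invariant. It remains to prove that it is tame.

\begin{claim}\label{c.piece}
Let $Y$ be a piece. A monotone sequence $(x_n)$ with only finitely many terms beyond each face of $Y$ converges in $\overline W$.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise, after extraction, the even terms converge to $\xi$ and the odd terms to $\eta$, where $\xi\ne\eta$ are in $\partial W$. Take disjoint closed neighborhoods $P$ of $\xi$ and $Q$ of $\eta$.

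If $x_n\notin Y$, let $D_n$ be the face of $Y$ beyond which it lies, and $H_n$ the half-space beyond $D_n$. Each face occurs finitely often, so the sets $H_n$ leave every ball. They are convex and contain $x_n$, and $D_n$ is within distance $1$ of $H_n$. By hyperbolicity, for large $n$ the set $D_n\cup H_n$ is contained in $P$ if $n$ is even, and in $Q$ if $n$ is odd. Discarding finitely many terms, we assume that this always holds, and that all even terms are in $P$ and all odd terms in $Q$.

Let $x_n\notin Y$ be an even term. Its two neighbors lie in $Q$, hence outside $D_n\cup H_n$. By Lemma \ref{l.adj}(1), we can replace $x_n$ by a point of $D_n\subset P\cap Y$ lying between these neighbors. After treating the even terms, we treat the odd terms in the same way. This gives a monotone sequence in $Y$ which lies alternately in $P$ and $Q$, contradicting the tameness of $Y$.
\end{proof}

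Now let $(x_n)$ be any monotone sequence in $W_k$. Suppose first that some edge $e$ has infinitely many terms on both sides. By (S1) and (S2), each closed arc which starts and ends in $X_e^+$ and meets $X_e^-$ contains a matched pair $c^-,c^+$. So we may enlarge the sequence, keeping it monotone, so that it contains infinitely many matched pairs of $e$.

Consider the terms in $X_e^-$, and let $Y$ be the piece containing $C_e^-$. None of these terms lies beyond $C_e^-$. By Claim \ref{c.faces} and Lemma \ref{l.adj}(2), the set of points beyond any other face of $Y$ has finite alternation with $C_e^-$, so it contains only finitely many terms. By Claim \ref{c.piece}, the terms in $X_e^-$ converge. So do those in $X_e^+$. The two limits agree, because matched points are at distance $1$.

Suppose next that every edge has all but finitely many terms on one side, and orient it towards that side. If some vertex of $\mathcal T$ has no outgoing edge, Claim \ref{c.piece} applies. Otherwise there is an infinite oriented ray. It gives convex half-spaces which leave every ball and each contain all but finitely many terms. By hyperbolicity, the sequence converges.
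\end{proof}

\subsection{The action on the circle}

We restrict the order of Proposition \ref{p.tame} to $\Gamma$, and obtain a tame left-invariant circular order.

\begin{lemma}\label{l.uniform}
There is an integer $K$ such that, for each finite set $F\subset\Gamma$, we have $\alt(F,\gamma F)\le K$ for all but finitely many $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that every point of a geodesic in the Cayley graph is within distance $\delta$ of $\Gamma$. The pairs of endpoints of bi-infinite geodesics passing within distance $\delta$ of the identity form a compact subset of $(\partial W)^2$ disjoint from the diagonal. Cover it by finitely many products $P_i\times Q_i$, where $P_i$ and $Q_i$ are open in $\overline W$ and have disjoint closures. By tameness, $K=\max_i\alt(P_i\cap\Gamma,Q_i\cap\Gamma)$ is finite.

Let $(\gamma_n)$ be a sequence of distinct elements. Take $h_n\in\Gamma$ within distance $\delta$ of the midpoint of a geodesic from the identity to $\gamma_n$. After extraction, $(h_n^{-1},h_n^{-1}\gamma_n)$ converges to a point of the compact set above, which lies in some $P_i\times Q_i$. For large $n$ we then have $h_n^{-1}F\subset P_i$ and $h_n^{-1}\gamma_nF\subset Q_i$. By invariance, $\alt(F,\gamma_nF)\le K$.
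\end{proof}

\begin{proof}[Proof of Theorem \ref{tC}]
The circular order has a dynamical realization (see \cite{Cal}), that is, an action of $\Gamma$ on $\T$ with an equivariant order-preserving embedding of $\Gamma$ in $\T$.

This action is non-elementary. Otherwise the rotation number would be a homomorphism, and $\Gamma'=[\Gamma,\Gamma]$ would fix a point of $\T$ (see \cite[\S3.1]{BCT}). Cutting at this point gives a left-invariant linear order on $\Gamma'$. Any two cofinal increasing sequences have subsequences which interleave into a single monotone sequence. By tameness they all have the same limit in $\partial W$, which is thus fixed by $\Gamma'$. This is impossible for an infinite normal subgroup of a non-elementary hyperbolic group.

Collapsing the gaps of the minimal set, if there are any, gives a minimal action \cite[\S5]{Ghy}. It comes with an equivariant, weakly order-preserving map $\iota:\Gamma\to\T$ with dense image. We show that this action is properly discontinuous on $\conf_M$, for $M=2K+2$.

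Otherwise there are distinct $\gamma_n\in\Gamma$ and cyclically ordered tuples $x^n\to x$ with $\gamma_n(x^n)\to y$ in $\conf_M$. With indices modulo $M$, choose $f_i\in\Gamma$ such that $\iota(f_i)\in(x_i,x_{i+1})$ for even $i$, and $\iota(f_i)\in(y_i,y_{i+1})$ for odd $i$. For large $n$, the arc $(\gamma_n(x_i^n),\gamma_n(x_{i+1}^n))$ contains $\iota(\gamma_nf_i)$ if $i$ is even, and $\iota(f_i)$ if $i$ is odd. So the set $F=\{f_1,\dots,f_M\}$ satisfies $\alt(F,\gamma_nF)\ge K+1$ for all large $n$. This contradicts Lemma \ref{l.uniform}.

Since $\Gamma$ is torsion-free, the stabilizer of every $M$-tuple is trivial. So the action is faithful and has at most $M-1$ fixed points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cD}]
Apply Theorem \ref{tC} to the reflection group of the compact right-angled $120$-cell in $\mathbb H^4$, and to the hyperbolic right-angled Coxeter groups of arbitrarily large virtual cohomological dimension constructed by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}.

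For the last statement, let $G$ be such a subgroup and $M=20N+1$. By Theorem \ref{tA}, the group $\widetilde G$ acts freely and properly discontinuously on the contractible $M$-manifold $\{x_1<\dots<x_M<x_1+1\}$. So $\operatorname{cd}\widetilde G\le M$. As $\widetilde G$ is an extension with kernel $\ZZ$ of a group $G$ with a finite classifying space, $\operatorname{cd}\widetilde G=\operatorname{cd}G+1$ (see \cite[\S5]{Bie}).
\end{proof}

\begin{remark}
The proof of Theorem \ref{tC} uses reflections to match the orders on adjacent pieces. We do not know whether every cubulated hyperbolic group has a finite-index subgroup acting on the circle with boundedly many fixed points.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Akh} A. Akhmedov, \emph{On groups of homeomorphisms of the interval with finitely many fixed points}, arXiv:1503.03850, revised version.

\bibitem{Bie} R. Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematics Notes, 1981.

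\bibitem{BG} V. V. Bludov and A. M. W. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. Lond. Math. Soc. \textbf{99} (2009).

\bibitem{BCT} C. Bonatti, J. Carnevale and M. Triestino, \emph{Non-locally discrete actions on the circle with at most $N$ fixed points}, Math. Z. \textbf{307} (2024), paper no. 6; arXiv:2306.11517.

\bibitem{Cal} D. Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. \textbf{7} (2004).

\bibitem{CT} J. W. Cannon and W. P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007).

\bibitem{Car25} J. Carnevale, \emph{Groups acting on the line with at most $2$ fixed points: an extension of Solodov's theorem}, C. R. Math. \textbf{363} (2025), 951--958.

\bibitem{Car26} J. Carnevale, \emph{Amalgamated free products of circle actions with a bounded number of fixed points}, arXiv:2604.23064.

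\bibitem{CJ} A. Casson and D. Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. \textbf{118} (1994).

\bibitem{CG} A. Clay and T. Ghaswala, \emph{Free products of circularly ordered groups with amalgamated subgroup}, J. Lond. Math. Soc. \textbf{100} (2019).

\bibitem{Dav} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Gab} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. \textbf{136} (1992).

\bibitem{Ghy} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. \textbf{47} (2001).

\bibitem{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. \textbf{78} (2003).

\bibitem{KT} K. Kim and M. Triestino, \emph{Ping-pong dynamics of hyperbolic-like actions with non-simple points}, arXiv:2506.01690.

\bibitem{Kov} N. Kova\v{c}evi\'c, \emph{Examples of M\"obius-like groups which are not M\"obius groups}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4823--4835.

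\bibitem{Mon} D. Monclair, \emph{Isometries of Lorentz surfaces and convergence groups}, arXiv:1402.7179.

\bibitem{Olv} P. J. Olver, \emph{Equivalence, invariants, and symmetry}, Cambridge University Press, 1995.

\bibitem{Tuk} P. Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. \textbf{391} (1988).

\end{thebibliography}

\end{document}
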